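\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\F{\mathcal F}
\def\C{\mathcal C}
\def\er{\mathbb R}
\def\zet{\mathbb Z}
\def\ep{\varepsilon}
\def\Lip{\operatorname{Lip}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\di{\,\mathrm d}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Lipschitz-free spaces over convex domains]{Rigidity of the representation of Lipschitz-free spaces over convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C\'uth, Kalenda and Kaplick\'y identified the Lipschitz-free space $\F(\Omega)$ over a $d$-dimensional convex domain with a quotient of the space of integrable vector fields on $\Omega$. We determine all convex domains $U$ whose quotient represents $\F(\Omega)$. It does so isomorphically if and only if $\dim U=d$ and, for $d\ge2$, isometrically if and only if $U$ is similar to $\Omega$. In particular, the spaces $\F(\er^d)$ are pairwise non-isomorphic. More generally, if $\F(\er^d)$ embeds into $\F(N)$ for a complete metric space $N$, then $N$ has a Lipschitz image of positive measure in $\er^d$.
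\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a metric space with a base point $0$, and let $\Lip_0(M)$ be the space of real Lipschitz functions on $M$ vanishing at $0$, normed by the best Lipschitz constant. The evaluations $\delta(x)$, $x\in M$, span a canonical predual of $\Lip_0(M)$, the \emph{Lipschitz-free space} $\F(M)$; see \cite{weaver}. These spaces are hard to tell apart even for very simple $M$. The standard test question is whether $\F(\er^2)$ and $\F(\er^3)$ are isomorphic. It is raised at the start of \cite{ckk}, the survey \cite{aliaga} calls it perhaps the most important problem of the theory, and it is still recorded as open in \cite{mason}.

For a nonempty convex open subset $U$ of a finite-dimensional normed space $G$, put
$$Z(U)=L^1(U,G)/\{g\in L^1(U,G):\ \dv g=0\text{ in the sense of distributions on }G\},$$
where $g$ is extended by zero outside $U$. C\'uth, Kalenda and Kaplick\'y \cite[Theorem 1.1]{ckk} proved that $\F(U)$ is canonically isometric to $Z(U)$. The case $U=\er^k$ is also due to Godefroy and Lerner \cite{gl}. Our main result turns this representation theorem into an equivalence, both isomorphically and isometrically.

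\begin{thm}\label{t:main}
Let $E$ and $G$ be real normed spaces of finite dimensions $d,k\ge1$, and let $\Omega\subset E$ and $U\subset G$ be nonempty convex open sets.
\begin{itemize}
\item[(a)] $\F(\Omega)$ is isomorphic to a subspace of $Z(U)$ if and only if $d\le k$. It is isomorphic to $Z(U)$ if and only if $d=k$.
\item[(b)] Let $d\ge2$. Then $\F(\Omega)$ is linearly isometric to $Z(U)$ if and only if some similarity $\theta\colon E\to G$ maps $\Omega$ onto $U$. Moreover, every surjective linear isometry $J\colon\F(\Omega)\to\F(U)$ has the form
$$J(\delta(x)-\delta(x'))=\pm r^{-1}\bigl(\delta(\theta x)-\delta(\theta x')\bigr),\qquad x,x'\in\Omega,$$
for a fixed sign and such a similarity $\theta$, of ratio $r$.
\end{itemize}
\end{thm}

Here a \emph{similarity of ratio $r>0$} is an affine bijection that multiplies all distances by $r$. Part (a) says that the number of components of the vector fields in the representation cannot be lowered, even if one only asks for an isomorphic embedding. In particular, $\F(\er^d)$ does not embed into $\F(\er^k)$ when $k<d$, which answers the question above. Part (b) says that the Banach space $\F(\Omega)$ determines both the norm of $E$ and the shape of $\Omega$. The restriction $d\ge2$ is necessary, as every interval gives the space $L^1$.

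The obstruction in (a) requires neither convexity nor a linear structure on the target.

\begin{thm}\label{t:general}
Let $M\subset\er^d$ be a set whose closure has positive Lebesgue measure, and let $N$ be a complete metric space. If $\F(M)$ is isomorphic to a subspace of $\F(N)$, then there are a compact set $K\subset N$ and a Lipschitz map $\Psi\colon N\to\er^d$ such that $\Psi(K)$ has positive Lebesgue measure.
\end{thm}

Thus $N$ must have positive $d$-dimensional Hausdorff measure. For example, the representation $\F(N)\cong Z(\er^d)$ fails for every closed null set $N\subset\er^d$, such as the Sierpi\'nski carpet in the plane. The method also shows that $C^1([0,1]^d)$ is not a quotient of $C^1([0,1]^k)$ for $k<d$; see the remark after Proposition~\ref{p:dim}.

The closest earlier results known to us are the following.

\begin{fact}\label{f:known}
\begin{enumerate}
\item If $M\subset\er^d$ has nonempty interior, then $\F(M)$ is isomorphic to $\F(\er^d)$.
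\item The representation of \cite{ckk} has versions for non-convex domains with the intrinsic metric, for Riemannian manifolds and, in terms of metric currents, for complete separable quasiconvex spaces.
\item $\F(\er^2)$ embeds neither into $\F(\er)=L^1$ nor into $\F(\er\times\zet^n)$.
\item Surjective linear isometries of $\F(M)$ are induced by dilations of $M$ if $M$ is complete and concave, or a $3$-connected graph.
\end{enumerate}
\end{fact}

Item (1) is Kaufmann's \cite[Corollary 3.5]{kauf}. For (2) see Flores \cite{flores}, Luggin \cite{luggin} and Bate, Caputo, Tak\'a\v c, Valentine and Wald \cite{bate}. The first half of (3), which gives the case $k=1$ of Theorem~\ref{t:main}(a), is due to Naor and Schechtman \cite{ns} and goes back to Kislyakov \cite{kis}. The second half is due to Kania and K\k{a}kol \cite{kk}. Item (4) is proved in \cite[Theorem 3.6]{aps} and \cite{cdt}, by matching extreme points of unit balls. That method does not apply to convex domains, and the case of $\er^d$ is left open in \cite{cdt}. In the terminology of that paper, Theorem~\ref{t:main}(b) shows that every convex domain of dimension at least two is Lipschitz-free rigid.

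Two natural questions are not settled here. We do not know whether the duals $\Lip_0(\er^d)$ are pairwise non-isomorphic, since our argument uses weak$^*$ continuity. Nor do we know whether $\F(M)$ is isomorphic to $\F(\er^d)$ for every $M\subset\er^d$ of positive measure.

\section{Preliminaries}

All spaces are real. We keep $E,G,\Omega,U,d,k$ as in Theorem~\ref{t:main}. After translations, both domains contain the origin, which is their base point. Lebesgue measure on $E$ or $G$ is denoted by $\lambda$, and $\ep_x$ is the Dirac measure at $x$. An operator defined on $\Lip_0$ is applied to an arbitrary Lipschitz function $f$ by first subtracting $f(0)$. Recall that a bounded sequence in $\Lip_0$ converges weak$^*$ if and only if it converges pointwise.

Besides Fact~\ref{f:known}(1), we use four published theorems.

\begin{fact}\label{f:tools}
\begin{itemize}
\item[(i)] \cite[Theorem 1.1 and Proposition 3.5]{ckk} The formula $\ip{R_Ug}{f}=\int_U\ip{f'}{g}\di\lambda$ defines an operator $R_U$ of $L^1(U,G)$ onto $\F(U)$, which induces an isometry of $Z(U)$ onto $\F(U)$.
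\item[(ii)] \cite[Theorem 1.1, applied to the divergence]{dpr} If the rows of a finite $\er^{d\times d}$-valued measure $\tau$ on $\er^d$ have zero distributional divergence, then $\det(\mathrm d\tau/\mathrm d|\tau|)=0$ almost everywhere with respect to the singular part of $|\tau|$.
\item[(iii)] \cite[Theorem 2.3]{anpp} If $N$ is a complete metric space, $W\subset\F(N)$ is weakly compact and $\ep>0$, then $W\subset\F(K)+\ep B_{\F(N)}$ for some compact $K\subset N$ containing the base point.
\item[(iv)] \cite{man} An isometry of a connected open subset of a normed space onto an open subset of another normed space extends to an affine isometry between the two spaces.
\end{itemize}
\end{fact}

Let $\C(G)$ be the linear span of $C^1_c(G)$ and the constants. By extension, truncation and mollification one obtains the following.
\begin{itemize}
\item[(A)] For every $L$-Lipschitz function $f$ on $U$ there are $L$-Lipschitz functions $f_j\in C^1_c(G)$ such that $f_j\to f$ uniformly on bounded subsets of $U$ and $f_j'\to f'$ almost everywhere on $U$.
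\end{itemize}

From now on $M$ is either $\Omega$ or a compact subset of $E$ of positive measure containing $0$, and $\mu$ is a probability measure on $M$ equivalent to $\lambda|_M$. For $h\in\Lip_0(M)$ let $h'\in L^\infty(\mu,E^*)$ be the derivative of a Lipschitz extension of $h$ to $E$. Almost everywhere on $M$ it does not depend on the extension. If $g\in L^1(M,E)$ is extended by zero, then $R_Eg$ annihilates the functions vanishing on $M$, so $R_Eg\in\F(M)$. Hence $h\mapsto h'$ is weak$^*$-to-weak$^*$ continuous.

Let $s(t)=\dist(t,2\zet)$. For $v\in E^*\setminus\{0\}$ put
$$s_n^v(x)=\tfrac1n s(nv(x)),\qquad \sigma_n^v(x)=s'(nv(x)).$$
Then $(s_n^v)'=\sigma_n^v\,v$ and $|\sigma_n^v|=1$ almost everywhere. Moreover $s_n^v\to0$ uniformly and $\sigma_n^v\to0$ weak$^*$ in $L^\infty(E)$. We drop the superscript when $v$ is fixed.

\begin{prop}\label{p:wave}
Let $(h_n)$ be bounded in $\Lip_0(M)$, $\varphi\in L^\infty(\mu)$ and $w\in\ker v$. Then $\int_M\varphi\,\sigma_n^v\ip{h_n'}{w}\di\mu\to0$.
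\end{prop}

\begin{proof}
Extend the $h_n$ to $E$ with the same Lipschitz constants. By density, we may replace $\varphi\mu$ by $g\lambda$ with $g\in C^1_c(E)$. As $\sigma_n$ is constant along lines parallel to $w$, the integral then equals $-\int\sigma_nh_n\partial_wg\di\lambda$. By the Arzel\`a--Ascoli theorem the functions $h_n\partial_wg$ lie in a norm compact subset of $L^1(E)$, and $\sigma_n\to0$ weak$^*$.
\end{proof}

\section{Proof of the main results}

The idea is as follows. An operator $J\colon\F(\Omega)\to\F(U)$ gives a map $f\mapsto(J^*f)'$ between gradients. We write this map as an integral against a measure on $\Omega\times\overline U$ whose density is a matrix $A^*(x,y)\colon G^*\to E^*$ (Proposition~\ref{p:kernel}). Since the output is always a gradient, a wave $s_n^v$ of high frequency can only be produced at points where $v$ lies in the range of $A^*$ (Proposition~\ref{p:osc}). If $k<d$, almost every $v$ misses almost all of these ranges, and (a) follows. For an isometry the same analysis has no room for loss, and this determines $J$ (Propositions~\ref{p:iso} and~\ref{p:sim}).

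Several ingredients are borrowed. Proposition~\ref{p:kernel} is the classical representation of an integral bilinear form. Testing a differential constraint on plane waves is the basic device of compensated compactness. Multiplying a uniformly null sequence by a cut-off function, at no asymptotic cost to the gradient, is a device of Bourgain \cite{bourgain}, used for $\F(\er^d)$ in \cite{mason}.

\begin{prop}\label{p:kernel}
Let $P$ be a locally compact Hausdorff space, $X$ a finite-dimensional normed space and $\mathcal X$ a subspace of $C_0(P,X^*)$. Let $\Lambda\colon\mathcal X\to L^\infty(\mu)$ be linear with $\norm\Lambda\le c$. Then there is an $X$-valued Radon measure $\tau$ on $M\times P$ such that the first marginal of $|\tau|$ is at most $c\mu$ and
$$\int_M\varphi\,\Lambda g\di\mu=\int_{M\times P}\varphi(x)\ip{g(p)}{\mathrm d\tau(x,p)}$$
for all $g\in\mathcal X$ and all bounded Borel functions $\varphi$.
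\end{prop}

\begin{proof}
Let $g_1,\dots,g_l\in\mathcal X$. For almost every $x$ the inequality $|\sum t_j\Lambda g_j(x)|\le c\norm{\sum t_jg_j}_\infty$ holds for all rational $t_j$, and hence for all real $t_j$. Take $t_j=\varphi_j(x)$ with $\varphi_j\in C_c(M)$ and integrate. We see that $\sum\varphi_j\otimes g_j\mapsto\sum\int\varphi_j\Lambda g_j\di\mu$ is a well-defined functional, dominated by the seminorm
$$\Xi\mapsto c\int_M\sup_{p}\norm{\Xi(x,p)}\di\mu(x)$$
on $C_0(M\times P,X^*)$. Extend it by the Hahn--Banach theorem, and let $\tau$ represent the extension. The domination gives $|\tau|(B\times P)\le c\mu(B)$ for open, and hence for Borel, sets $B\subset M$. This in turn extends the formula from $C_c(M)$ to bounded Borel $\varphi$.
\end{proof}

We now fix a linear map $S\colon\C(G)\to\Lip_0(M)$ such that
\begin{equation}\label{e:S}
\norm{Sf}\le\sup\nolimits_U\norm{f'},
\end{equation}
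and put $Tf=(Sf)'$. Let $E_0$ be a countable dense subset of $E$ containing a basis $e_1,\dots,e_d$. For each $e\in E_0$ apply Proposition~\ref{p:kernel} to the map $f'|_{\overline U}\mapsto\ip{Tf}{e}$, and let $m$ be a weighted sum of the variations of the resulting measures. Then $m$ is a finite measure on $M\times\overline U$, and there are Borel functions $a_e\in L^1(m,G)$, $e\in E_0$, such that
\begin{gather}
\int\varphi\ip{Tf}{e}\di\mu=\int\varphi(x)\ip{f'(y)}{a_e(x,y)}\di m,\label{e:rep}\\
\int_{B\times\overline U}\norm{a_e}\di m\le\norm e\,\mu(B)\label{e:mass}
\end{gather}
for $f\in\C(G)$, bounded Borel $\varphi$ and Borel $B\subset M$. Define linear maps $A(x,y)\colon E\to G$ by $Ae_i=a_{e_i}$. By linearity, \eqref{e:rep} holds for every $e\in E$ with $Ae$ in place of $a_e$. The representing measures are not unique, so $a_e$ may differ from $Ae$. We therefore put
\begin{align*}
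V(x,y)&=\{A(x,y)^*\xi:\ \xi\in G^*,\ \ip{\xi}{a_e(x,y)-A(x,y)e}=0\text{ for all }e\in E_0\},\\
\Sigma&=\{(x,y):V(x,y)=E^*\}.
\end{align*}
Thus $V$ is a Borel field of subspaces of $E^*$. If $k<d$, then $\Sigma=\emptyset$. If $k=d$, then on $\Sigma$ the map $A$ is invertible and $a_e=Ae$ for all $e\in E_0$.

Call $v\in E^*\setminus\{0\}$ \emph{generic} if $m\{(x,y)\notin\Sigma:v\in V(x,y)\}=0$. This property is invariant under scaling. Proper subspaces are Lebesgue null, so by Fubini's theorem almost every $v$ is generic.

\begin{prop}\label{p:osc}
Let $v$ be generic, and let $n$ run through an infinite set of positive integers. Suppose that $f_n\in\C(G)$ are $L$-Lipschitz on $U$, that $f_n\to0$ locally uniformly on $\overline U$, and that $\int\sigma_n^vTf_n\di\mu\to\zeta\in E^*$. Then there are $\chi\in L^\infty(m,G^*)$ and $t\in L^1(m)$ such that
$$\norm\chi\le L,\qquad A^*\chi=tv,\qquad t=0\text{ off }\Sigma$$
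$m$-almost everywhere, and $\zeta=(\int t\di m)\,v$.
\end{prop}

\begin{proof}
After passing to a subsequence, $\sigma_n(x)f_n'(y)$ converges weak$^*$ in $L^\infty(m,G^*)$ to some $\chi$ with $\norm\chi\le L$. Let $\varphi\in C_c(M)$ and $\psi\in C^1_c(G)$. Then $(\psi f_n)'-\psi f_n'=f_n\psi'\to0$ uniformly on $\overline U$. Hence \eqref{e:rep}, applied to $\varphi\sigma_n$ and $\psi f_n$, gives for every $e\in E$
$$\int\varphi(x)\psi(y)\ip{\chi}{Ae}\di m=\lim_n\int\varphi\,\sigma_n\ip{T(\psi f_n)}{e}\di\mu .$$
For $e\in E_0$ the same holds with $a_e$ in place of $Ae$. The products $\varphi(x)\psi(y)$ determine finite measures on $M\times\overline U$. So $\ip{\chi}{a_e-Ae}=0$ almost everywhere for $e\in E_0$, and thus $A^*\chi\in V$ almost everywhere.

The sequence $S(\psi f_n)$ is bounded by \eqref{e:S}. By Proposition~\ref{p:wave}, the limit above is therefore zero when $e\in\ker v$. Applying this to a basis of $\ker v$, we get $A^*\chi=tv$ for some $t\in L^1(m)$. Since $tv\in V$ and $v$ is generic, $t=0$ almost everywhere off $\Sigma$. Finally, \eqref{e:rep} applied to $\sigma_n$ and $f_n$ gives $\zeta=\int A^*\chi\di m$.
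\end{proof}

\begin{prop}\label{p:dim}
Let $k<d$ and let $v$ be generic. Then $\int\sigma_n^vTf_n\di\mu\to0$ for every sequence $f_n\in\C(G)$ that is uniformly Lipschitz on $U$.
\end{prop}

\begin{proof}
Suppose not. As $S$ vanishes on constants, we may assume $f_n(0)=0$. Along a subsequence, the integrals converge to some $\zeta\ne0$ and $f_n$ converges locally uniformly on $\overline U$. For fixed $j$ we have $\int\sigma_nTf_j\di\mu\to0$. So we can choose indices $j(n)$ in the subsequence, tending to infinity so slowly that $\int\sigma_nTf_{j(n)}\di\mu\to0$. Proposition~\ref{p:osc} applies to $f_n-f_{j(n)}$. Since $\Sigma=\emptyset$, it gives $\zeta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
By Fact~\ref{f:tools}(i) we may replace $Z(U)$ by $\F(U)$. Both ``if'' parts follow from Fact~\ref{f:known}(1) and the inclusion $\F(\er^d)\subset\F(\er^k)$ for $d\le k$.

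Suppose that $k<d$ and that $J\colon\F(\Omega)\to\F(U)$ is an isomorphic embedding with $\norm J\le1$. Take $M=\Omega$ and $Sf=J^*(f|_U)$. Then \eqref{e:S} holds because $U$ is convex. Fix a generic $v$. Since $J^*$ is onto, there is a bounded sequence $f_n\in\Lip_0(U)$ with $J^*f_n=s_n^v$, and then $\int\sigma_n(J^*f_n)'\di\mu=v$. By (A) and weak$^*$ continuity, we can replace $f_n$ by a member of $\C(G)$ with the same Lipschitz bound, changing this integral by at most $1/n$. This contradicts Proposition~\ref{p:dim}. So an embedding forces $d\le k$, and by symmetry an isomorphism forces $d=k$.
\end{proof}

\begin{remark}
Proposition~\ref{p:dim} does not assume weak$^*$ continuity. It also shows that, for $k<d$, no bounded operator $Q\colon C^1([0,1]^k)\to C^1([0,1]^d)$ is onto. For $k=1$ this is due to Kislyakov \cite{kis}, the non-isomorphism being due to Henkin \cite{henkin}.

Indeed, take $M=[0,1]^d$ and $U=G=\er^k$, and let $Sf$ be $Q((f-f(0))|_{[0,1]^k})$ minus its value at $0$. After scaling $Q$, \eqref{e:S} holds. Let $v$ be generic. If $Q$ were onto, the functions $-\cos(\pi nv(x))/(\pi n)$ would have a bounded sequence of preimages, which extend to a bounded sequence $f_n$ in $C^1_c(\er^k)$. Then $Tf_n=\sin(\pi nv(x))\,v-f_n(0)(Q1)'$. Hence $\int\sigma_nTf_n\di\mu\to\frac2\pi v\neq0$, contradicting Proposition~\ref{p:dim}.
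\end{remark}

The next proposition is needed both for part (b) and for Theorem~\ref{t:general}. Fact~\ref{f:tools}(ii) is used in a similar way in \cite{dmr}.

\begin{prop}\label{p:null}
Let $\nu$ be a finite Borel measure on a Polish space $X$, let $\Psi\colon X\to\er^d$ be Borel, and let $B\in L^\infty(\nu,\er^{d\times d})$. Suppose that $B\,\nabla u_n(\Psi)\to0$ weak$^*$ in $L^\infty(\nu,\er^d)$ whenever $u_n\in C^1_c(\er^d)$ are uniformly Lipschitz and tend to $0$ uniformly. Then $\det B=0$ $\nu$-almost everywhere on $\Psi^{-1}(O)$, for every Lebesgue null Borel set $O\subset\er^d$.
\end{prop}

\begin{proof}
Fix a Borel set $C\subset X$, and let $\tau$ be a row of the image measure $\Psi_\#(1_CB\nu)$. Let $(\kappa_j)$ be even mollifiers. If $u_j\in C^1_c(\er^d)$ are $1$-Lipschitz, the hypothesis applies to $u_j*\kappa_j-u_j$. It follows that
$$\int\nabla u\cdot(\tau*\kappa_j)\di\lambda\to\int\nabla u\cdot\mathrm d\tau$$
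uniformly over all $1$-Lipschitz $u\in C^1_c(\er^d)$. These functions norm $\F(\er^d)$ by (A), so $R_{\er^d}(\tau*\kappa_j)$ is a Cauchy sequence. By Fact~\ref{f:tools}(i) its limit is $R_{\er^d}g$ for some integrable field $g$. Thus $\dv(\tau-g\lambda)=0$.

So $\Psi_\#(1_CB\nu)$ differs from a measure with divergence-free rows by an absolutely continuous measure. By Fact~\ref{f:tools}(ii), the conditional expectation $\mathbb E[1_CB\,|\,\Psi]$ has zero determinant almost everywhere on $\Psi^{-1}(O)$.

Now take a refining sequence of finite Borel partitions $\mathcal P_j$ generating the Borel $\sigma$-algebra of $X$. On $C\in\mathcal P_j$, the conditional expectation of $B$ given $\Psi$ and $\mathcal P_j$ equals $\mathbb E[1_CB\,|\,\Psi]/\mathbb E[1_C\,|\,\Psi]$. Its determinant therefore vanishes almost everywhere on $\Psi^{-1}(O)$, and the martingale convergence theorem finishes the proof.
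\end{proof}

In the next two propositions $M=\Omega$, $d=k\ge2$, and $J\colon\F(\Omega)\to\F(U)$ is a surjective linear isometry. We take $S=J^*$ and write $Tf=(J^*f)'$ for every Lipschitz function $f$ on $U$.

\begin{prop}\label{p:iso}
There are a probability measure $m=\int\ep_x\otimes m_x\di\mu(x)$ on $\Omega\times U$, whose second marginal is absolutely continuous, and a Borel map $A$ from $\Omega\times U$ to the linear isometries of $E$ onto $G$, such that for every Lipschitz function $f$ on $U$
\begin{equation}\label{e:iso}
Tf(x)=\int A(x,y)^*f'(y)\di m_x(y)\quad\text{for almost every }x.
\end{equation}
\end{prop}

\begin{proof}
We start from the objects $m,a_e,A,\Sigma$ constructed above. Let $p$ be the norm of $E^*$, and for $(x,y)\in\Sigma$ let $q(v)=\norm{(A^*)^{-1}v}$. This is a norm on $E^*$ depending on $(x,y)$. Since $a_e=Ae$ on $\Sigma$, \eqref{e:mass} and the density of $E_0$ give $\int_\Sigma\norm{Ae}\di m\le\norm e$ for all $e\in E$.

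Let $v$ be a generic unit functional, and choose $e\in E$ with $\norm e=v(e)=1$. The functions $f_n=(J^{-1})^*s_n^v$ are $1$-Lipschitz and tend to $0$ pointwise, and $\int\sigma_nTf_n\di\mu=v$. By (A) we can replace them by functions satisfying the hypotheses of Proposition~\ref{p:osc} with $L=1$ and $\zeta=v$. We obtain $t$ with $\int_\Sigma t\di m=1$ and $|t|\,q(v)\le1$ on $\Sigma$. Also
\begin{equation}\label{e:sub}
v'(e)=\ip{(A^*)^{-1}v'}{Ae}\le q(v')\norm{Ae}\qquad\text{for all }v'\in E^*.
\end{equation}
Consequently
$$1=\int_\Sigma t\di m\le\int_\Sigma\frac{\mathrm dm}{q(v)}\le\int_\Sigma\norm{Ae}\di m\le1 .$$
So $\int_\Sigma\norm{Ae}\di m=1$, and $q(v)\norm{Ae}=1$ almost everywhere on $\Sigma$.

If $p$ is differentiable at $v$, then $e=p'(v)$. By homogeneity and Fubini's theorem, almost every $(x,y)\in\Sigma$ has the following property: for almost every $v\in E^*$ we have $q(v)\norm{Ae}=p(v)$, where $e=p'(v)$. For such $v$, equality holds in \eqref{e:sub} at $v'=v$. If $q$ is also differentiable at $v$, it follows that
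$$q'(v)=\frac{e}{\norm{Ae}}=\frac{q(v)}{p(v)}\,p'(v).$$
Thus the locally Lipschitz function $q/p$ has zero derivative almost everywhere on the connected set $E^*\setminus\{0\}$, and so it is constant. Hence, almost everywhere on $\Sigma$, the map $A$ is $c(x,y)$ times an isometry, where $c>0$ and $\int_\Sigma c\di m=1$.

For $e\in E_0$ we now have $\int_\Sigma\norm{a_e}\di m=\norm e$. By \eqref{e:mass}, $a_e=0$ almost everywhere off $\Sigma$, and the first marginal of $c\,m|_\Sigma$ is $\mu$. Replace $m$ by $c\,m|_\Sigma$ and $A$ by $A/c$, redefining $A$ on an $m$-null set. Disintegrating $m$, we get \eqref{e:iso} for $f\in\C(G)$, with $m$ a measure on $\Omega\times\overline U$.

Let $u_n\in C^1_c(G)$ be uniformly Lipschitz and uniformly null. For $\varphi\in C_c(\Omega)$ and $\psi\in C^1_c(G)$, weak$^*$ continuity gives
$$\int\varphi(x)\psi(y)A^*u_n'(y)\di m=\int\varphi\,T(\psi u_n)\di\mu+o(1)\to0 .$$
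So Proposition~\ref{p:null} applies, in coordinates, with $B=A^*$ and $\Psi(x,y)=y$. Since $A$ is invertible, the second marginal of $m$ is absolutely continuous. In particular $m(\Omega\times\partial U)=0$. By (A), weak$^*$ continuity and dominated convergence, \eqref{e:iso} extends to all Lipschitz $f$.
\end{proof}

\begin{prop}\label{p:sim}
There are $\gamma\ne0$ and a similarity $\theta$ of ratio $|\gamma|$ such that $\theta(\Omega)=U$ and $J(\delta(x)-\delta(x'))=\gamma^{-1}(\delta(\theta x)-\delta(\theta x'))$ for all $x,x'\in\Omega$.
\end{prop}

\begin{proof}
Let $m_x,A$ and $\tilde m_y,\tilde A$ be given by Proposition~\ref{p:iso} for $J$ and $J^{-1}$, respectively. Write $\tilde Th=((J^{-1})^*h)'$.

\emph{Step 1: the measures $m_x$ and $\tilde m_y$ are Dirac measures.} The second marginal of $m$ is absolutely continuous, so the two formulas \eqref{e:iso} can be composed. For $h\in C^1_c(E)$ this gives
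$$\norm{h'(x)}\le\iint\norm{h'(x')}\di\tilde m_y(x')\di m_x(y)$$
for almost every $x$. By separability, the exceptional set can be chosen independently of $h$. Take $h_0\in C^1_c(E)$ with $\norm{h_0'(0)}=\max\norm{h_0'}=1$, apply the inequality to $h(x')=h_0(j(x'-x))/j$, and let $j\to\infty$. We obtain the first of the following statements, and the second follows by symmetry.
\begin{itemize}
\item For almost every $x$, we have $\tilde m_y=\ep_x$ for $m_x$-almost every $y$.
\item For almost every $y$, we have $m_x=\ep_y$ for $\tilde m_y$-almost every $x$.
\end{itemize}
By absolute continuity of the second marginal of $\tilde m$, for almost every $y$ the first statement holds at $\tilde m_y$-almost every $x$. Together with the second, this gives a point $\eta(y)$ with $\tilde m_y=\ep_{\eta(y)}$ and $m_{\eta(y)}=\ep_y$. Symmetrically, $m_x=\ep_{\theta(x)}$ and $\tilde m_{\theta(x)}=\ep_x$ for almost every $x$. The measurable maps $\theta$ and $\eta$ are mutually inverse almost everywhere, and under both of them null sets have null preimages. Suppressing the second variable of $A$ and $\tilde A$, we have almost everywhere
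\begin{equation}\label{e:comp}
Tf(x)=A(x)^*f'(\theta x),\qquad\tilde Th(y)=\tilde A(y)^*h'(\eta y).
\end{equation}

\emph{Step 2: $\eta$ is Lipschitz.} Define a Lipschitz map $H\colon U\to E$ by $v\circ H=(J^{-1})^*(v|_\Omega)$ for $v\in E^*$. Then $T(v\circ H)=v$. Put $\Gamma=H\circ\theta$, and let $\beta$ be a primitive of $\arctan$. For $f=\beta\circ v\circ H$, the chain rule and \eqref{e:comp} give
$$(J^*f)'(x)=\arctan\bigl(v(\Gamma(x))\bigr)\,v\quad\text{almost everywhere}.$$
Let $w\in\ker v$. Since $\Omega$ is convex, $J^*f(x+w)=J^*f(x)$ on $\Omega\cap(\Omega-w)$. Differentiating, we get $v(\Gamma(x+w))=v(\Gamma(x))$ for almost every $x$ in this set. Fix $w\ne0$ and let $v$ run through a basis of the annihilator of $w$. It follows that $\Gamma(x+w)-\Gamma(x)\in\er w$ almost everywhere. By Fubini's theorem,
$$\Gamma(x)-\Gamma(x')\in\er(x-x')\quad\text{for almost every pair }(x,x').$$
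Choose $x_0\ne x_1$ such that this relation holds for the pair $(x_0,x_1)$, and for the pairs $(x,x_0)$ and $(x,x_1)$ for almost every $x$. Write $\Gamma(x_1)-\Gamma(x_0)=\gamma(x_1-x_0)$. As $d\ge2$, the vectors $x-x_0$ and $x-x_1$ are independent for almost every $x$. Comparing the three relations then gives $\Gamma(x)-\Gamma(x_0)=\gamma(x-x_0)$.

Thus $H=\gamma\eta+b$ almost everywhere, for some $b\in E$. The map $H$ is not constant, so $\gamma\ne0$. After a change on a null set, $\eta=(H-b)/\gamma$ is a Lipschitz map of $U$ into $\overline\Omega$.

\emph{Step 3: conclusion.} Taking $h=v$ in \eqref{e:comp}, we find $\tilde A=H'=\gamma\eta'$. Hence $\tilde Th=\gamma(h\circ\eta)'$ for $h\in C^1_c(E)$. By (A) these functions separate the points of $\F(\Omega)=\F(\overline\Omega)$, so
$$J^{-1}(\delta(y)-\delta(y'))=\gamma\bigl(\delta(\eta y)-\delta(\eta y')\bigr),\qquad y,y'\in U.$$
Taking norms shows that $\gamma\eta$ preserves distances. Its range is open by invariance of domain. By Fact~\ref{f:tools}(iv), $\eta$ extends to a similarity of ratio $1/|\gamma|$. The convex open set $\eta(U)$ lies in $\overline\Omega$ and contains almost every point of $\Omega$, so it equals $\Omega$. The similarity $\theta=\eta^{-1}$ is as required.
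\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
A similarity of $\Omega$ onto $U$ induces an isometry of $\F(\Omega)$ onto $\F(U)$ by the stated formula, and $\F(U)$ is isometric to $Z(U)$. Conversely, a surjective linear isometry forces $k=d$ by part (a), and Proposition~\ref{p:sim} applies.
\end{proof}

It remains to treat an arbitrary target $N$. We replace the gradient by de Leeuw's transform, and the matrix $A^*$ by a derivation in the spirit of Weaver \cite{weaver}.

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $E=\er^d$. Passing to a compact subset of $\overline M$ and translating, we may assume that $M$ is compact, has positive measure and contains $0$. Let $J\colon\F(M)\to\F(N)$ be an isomorphic embedding with $\norm J\le1$, and put $Tf=(J^*f)'$. The range of $J$ is separable, so we may assume that $N$ is separable; Lipschitz maps from a subset into $\er^d$ extend. Denote the metric of $N$ by $\rho$.

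Choose $L$ such that every $h$ in the unit ball of $\Lip_0(M)$ has a $J^*$-preimage of norm at most $L/2$. The functionals $f\mapsto\int\ip{Tf}{g}\di\mu$, where $\norm g_{L^\infty(\mu,E)}\le1$, form a weakly compact subset $W$ of $\F(N)$, because the unit ball of $L^\infty(\mu,E)$ is weakly compact in $L^1(\mu,E)$. By Fact~\ref{f:tools}(iii) there is a compact set $K\ni0$ with
\begin{equation}\label{e:tight}
W\subset\F(K)+(4L)^{-1}B_{\F(N)}.
\end{equation}

\emph{Step 1: a derivation.} Let $P$ be the \v Cech--Stone compactification of $\{(p,q)\in N^2:p\ne q\}$. For Lipschitz $f$, let $\Phi f\in C(P)$ be the extension of $(f(p)-f(q))/\rho(p,q)$. Applying Proposition~\ref{p:kernel} to each coordinate, we get a finite measure $m$ on $M\times P$ and $a\in L^\infty(m,E^*)$ such that
$$\int\varphi\,Tf\di\mu=\int\varphi(x)\,\Phi f(\omega)\,a(x,\omega)\di m$$
for all Lipschitz $f$ and bounded Borel $\varphi$.

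Let $\Delta\subset P$ be the zero set of the extension of $\min\{1,\dist(p,K)+\rho(p,q)\}$. Since $K$ is compact, there is a continuous map $\pi\colon\Delta\to K$ such that $p$ and $q$ tend to $\pi(\omega)$ as $(p,q)\to\omega\in\Delta$. Let $\nu$ be the image of $m|_{M\times\Delta}$ under $(x,\omega)\mapsto(x,\pi(\omega))$. Let $Df\in L^\infty(\nu,E^*)$ be the density of the image of $(\Phi f)\,a\,m|_{M\times\Delta}$ under the same map.

The operator $D$ is linear and bounded, and $Df$ depends only on the values of $f$ near $K$. If $\Psi\colon N\to\er^l$ is Lipschitz, $u\in C^1(\er^l)$ and $u\circ\Psi$ is Lipschitz, then $\Phi(u\circ\Psi)=\sum_j\partial_ju(\Psi\circ\pi)\,\Phi\Psi_j$ on $\Delta$. Hence
\begin{equation}\label{e:chain}
D(u\circ\Psi)(x,y)=\sum_j\partial_ju(\Psi(y))\,D\Psi_j(x,y).
\end{equation}
In particular, $D$ satisfies the Leibniz rule on bounded Lipschitz functions.

\emph{Step 2: null sequences.} Let $f_n$ be $L'$-Lipschitz functions, $L'>0$, that tend to $0$ uniformly on $K$. Put
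$$b_n=\bigl(\max\nolimits_K|f_n|+\tfrac1n-L'\dist(\cdot,K)\bigr)_+,\qquad\tilde f_n=\max\{-b_n,\min\{f_n,b_n\}\}.$$
Then $\tilde f_n$ is $L'$-Lipschitz and equals $f_n$ near $K$. Moreover $\tilde f_n\to0$ uniformly, and the supports of $\tilde f_n$ shrink to $K$.

Let $\psi$ be a bounded Lipschitz function. The functions $\Phi(\psi\tilde f_n)$ are uniformly bounded. For each $\ep>0$ they tend to $0$ uniformly on the set of pairs with $\dist(p,K)+\rho(p,q)\ge\ep$, so they tend to $0$ pointwise off $\Delta$. Also $D(\psi\tilde f_n)-\psi Df_n=f_nD\psi\to0$ uniformly. By dominated convergence,
\begin{equation}\label{e:loc}
\sup_{|\varphi|\le1}\Bigl\|\int\varphi(x)\psi(y)Df_n\di\nu-\int\varphi\,T(\psi\tilde f_n)\di\mu\Bigr\|\to0 ,
\end{equation}
the supremum being over Borel functions $\varphi$. The products $\varphi(x)\psi(y)$ span a dense subspace of $L^1(\nu)$. So \eqref{e:loc}, combined with the weak$^*$ continuity of $T$ and with Proposition~\ref{p:wave}, respectively, yields
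\begin{equation}\label{e:null}
Df_n\to0\quad\text{and}\quad\sigma_n^v\ip{Df_n}{w}\to0\quad\text{weak$^*$, whenever }w\in\ker v.
\end{equation}

\emph{Step 3: $D$ has full rank somewhere.} Choose a sequence $(g_j)$ of Lipschitz functions for which $\int\dim V\di\nu$ is maximal, where $V(x,y)=\operatorname{span}_jDg_j(x,y)$. The maximum is attained because countably many sequences can be merged into one. Then $Df\in V$ almost everywhere, for every Lipschitz $f$.

Let $\norm v=\norm e=v(e)=1$. Take preimages of the functions $s_n^v$ of norm at most $L/2$, pass to a weak$^*$ convergent subsequence and subtract its limit, which lies in $\ker J^*$. This gives a weak$^*$ null sequence $f_n$ with $\norm{f_n}\le L$ and $J^*f_n=s_n^v$, indexed by an infinite set of integers. We have $\int\sigma_n\ip{Tf_n}{e}\di\mu=1$. The function $f_n-\tilde f_n$ vanishes on $K$ and has norm at most $2L$, so \eqref{e:tight} gives $\int\sigma_n\ip{T\tilde f_n}{e}\di\mu\ge\frac12$.

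Let $\zeta\in L^\infty(\nu,E^*)$ be a weak$^*$ cluster point of $\sigma_nDf_n$. It takes values in $V$. It is nonzero by \eqref{e:loc} with $\psi=1$, and it is pointwise a multiple of $v$ by \eqref{e:null}. Hence $\nu\{(x,y):v\in V(x,y)\}>0$ for every $v\ne0$. By Fubini's theorem, $V=E^*$ on a set of positive measure.

Thus we can choose $\Psi_1,\dots,\Psi_d$ among the $g_j$ so that the matrix $B$ with columns $D\Psi_j$ is invertible on a set of positive $\nu$-measure. Put $\Psi=(\Psi_1,\dots,\Psi_d)$. By \eqref{e:chain} and \eqref{e:null}, Proposition~\ref{p:null} applies to $B$ and the map $(x,y)\mapsto\Psi(y)$ on $M\times K$. Therefore the compact set $\Psi(K)$ is not Lebesgue null.
\end{proof}

\end{document}
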